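# Local Lagrangian knots and the failure of the nearby Lagrangian conjecture for spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $n$ we construct a Lagrangian $\mathbb R^n\subset\mathbb R^{2n}$ that is flat outside a compact set but is not Hamiltonian isotopic to the flat plane. This settles the symplectic form of Arnold's problem on Lagrangian knots in all large dimensions. We also show that the nearby Lagrangian conjecture is false for all spheres and tori of large dimension, and for every closed spin$^c$ manifold of large odd dimension.

## 1. Introduction

A *local Lagrangian knot* is the image of a Lagrangian embedding $\mathbb R^n\to T^*\mathbb R^n$ that equals the zero section outside a compact set. It is *trivial* if a compactly supported Hamiltonian isotopy carries it to the zero section. For $n\ge2$, this is equivalent to the existence of a Lagrangian isotopy to the zero section that is fixed outside a compact set.

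The question whether nontrivial local knots exist goes back to Arnold [Ar]. Its global counterpart is the nearby Lagrangian conjecture for a closed manifold $Q$: every closed exact Lagrangian in $T^*Q$ is Hamiltonian isotopic to the zero section.

### Previous results

Eliashberg and Polterovich [EP] proved that local knots are trivial for $n=2$. For $n\ge4$ they are smoothly trivial by Haefliger's theorem [Hae]. Ekholm and Smith [ES] proved smooth triviality in the complement of a parallel plane. Asplund, Deshmukh and Pieloch [ADP] extended this to nearby Lagrangian cocores in many Weinstein sectors. Kragh [Kr] related local knots to Waldhausen's algebraic K-theory and proved that their stable Gauss maps vanish.

Nearby Lagrangians are simple homotopy equivalent to the base [AK] and satisfy further tangential constraints [ACGK, AACK]. The conjecture holds for several surfaces, including $S^2$ and $T^2$ [Hi, DGI]. Álvarez-Gavela, Igusa and Sullivan [AIS] constructed Legendrians with nontrivial tube torsion, whose Lagrangian projections need not be embedded. In 2026, OpenAI [OAI] disproved the conjecture for $Q=S^9\times S^{N-1}$, for some large even $N$. That obstruction lives on the factor $S^9$.

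To my knowledge, no nontrivial local knot was known, and the conjecture was open for every sphere and torus of dimension at least three.

### New results

There is an integer $n_0$ for which the following hold.

**Theorem A.** *Let $n\ge n_0$.*

1. *There is a nontrivial local Lagrangian knot in $\mathbb R^{2n}$. It is not the image of the flat plane under any compactly supported symplectomorphism.*
2. *If $Q$ is $S^n$, or any homotopy $n$-sphere, then $T^*Q$ contains an exact Lagrangian diffeomorphic to $Q$ that is not Hamiltonian isotopic to the zero section.*

*Moreover, the number of Hamiltonian isotopy classes of local knots tends to infinity as $n\to\infty$ through odd integers.*

**Theorem B.** *Let $n\ge n_0$ be odd and let $Q$ be a closed connected manifold. Suppose there are a closed connected spin$^c$ $n$-manifold $Y$ and maps $Y\to Q\to S^n$ whose composite has odd degree. Then $T^*Q$ contains an exact Lagrangian diffeomorphic to $Q$ that is not Hamiltonian isotopic to the zero section. This applies to:*

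- *every closed spin$^c$ manifold of odd dimension at least $n_0$;*
- *every closed spin$^c$ manifold of dimension greater than $n_0$ with positive first Betti number, in particular tori;*
- *the product of any of these with an arbitrary closed connected manifold.*

The Hamiltonian version of the unknotting question of [ADP] therefore has a negative answer.

**Corollary C.** *Let $n\ge n_0$, and let $M$ be an $n$-manifold covered by an open subset of $\mathbb R^n$, such as $\mathbb R^n$, $T^n$, or $S^{n-k}\times\mathbb R^k$ with $k\ge1$. Any fibre of $T^*M$ can be modified in an arbitrarily small ball to give a Lagrangian plane that is smoothly isotopic, but not Hamiltonian isotopic, to that fibre. Here isotopies have compact support.*

The constant $n_0$ is not made explicit. All the examples are diffeomorphic to the base, so they do not decide the smooth version of the conjecture.

### Method

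We use generating functions whose behaviour at infinity is a family of Waldhausen's tubes. The device that makes our Lagrangians embedded is due to [OAI]. It realizes a family of tubes in $\mathbb R^N$ at the cost of an extra factor $S^{N-1}$ in the base. If that example is placed in a ball in the obvious way, its invariant vanishes, because the standard framed sphere bounds.

We instead use framed manifolds that *fibre* over $S^{N-1}$, built from exotic spheres deep in the Gromoll filtration. This lets us compose a low-dimensional family of tubes with maps of much higher degree. We then find such composites that remain nontrivial. In odd dimensions they are $v_1$-periodic at the prime 2. In even dimensions they are products of $\beta$-elements at a prime of size about $n^{1/3}$.

## 2. Tubes

Let $\mathcal T_N$ be the space of $C^1$ functions $g:\mathbb R^N\to\mathbb R$ that satisfy $g(tw)=t^2g(w)$ for $t>0$ and have no critical point other than $0$. Equivalently, $0$ is a regular value of $g|_{S^{N-1}}$. We use the $C^1$ topology on the sphere. Compact families can be approximated by families that are smooth for $w\ne0$.

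Put $A(g)=\{g\le0\}\cap S^{N-1}$. The defining functions of a given domain form a convex set. Hence two smooth families in $\mathcal T_N$ are homotopic exactly when their families of domains are isotopic.

For $N=k+l$, let $\mathcal T_{k,l}$ be the component of the base point
$$g_0=-|w_-|^2+|w_+|^2,\qquad (w_-,w_+)\in\mathbb R^k\times\mathbb R^l.$$
A *marking* of $g\in\mathcal T_{k,l}$ is a continuous map $\phi:\mathbb R^k\to\mathbb R^N$, positively homogeneous of degree one, that restricts to a homotopy equivalence $\mathbb R^k\setminus0\to\{g<0\}$. Let $\mathcal F_{k,l}$ be the space of pairs $(g,\phi)$. The sets $\{g<0\}$ form a locally trivial family, so $\mathcal F_{k,l}\to\mathcal T_{k,l}$ is a Serre fibration. We use two subspaces:

- $\mathcal G_{k,l}$, where $g$ is a quadratic form;
- $\mathcal E_{k,l}$, where $\phi$ is the standard inclusion and $g>0$ on $\mathbb R^l\setminus0$.

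There are commuting stabilizations
$$(g,\phi)\mapsto(g\oplus s^2,(\phi,0)),\qquad (g,\phi)\mapsto(-s^2\oplus g,\mathrm{id}\times\phi).$$
Write $\mathcal F$ and $\mathcal G$ for the homotopy colimits. A nondegenerate quadratic form is determined up to contractible choice by its negative eigenspace. So $\mathcal G$ classifies stable vector bundles with a fibre homotopy trivialization:
$$\mathcal G\simeq G/O.$$

The map $\nabla g\circ(\nabla g_0)^{-1}$ induces a degree-one self-map $\Gamma(g)$ of $S^{N-1}$. This defines $\Gamma:\mathcal F_{k,l}\to SG(N)$ and, stably, $\Gamma:\mathcal F\to SG$. Recall that $SG\simeq\Omega^\infty_0\mathbb S$ as a space.

Let $H(M)$ be the space of smooth $h$-cobordisms on $M$, and let $\mathcal H$ be the stable $h$-cobordism space of a point. We use the following standard results [Ig, WJR].

- $\mathcal H\simeq\Omega^\infty\Sigma^{-1}Wh$, where $Wh$ is the smooth Whitehead spectrum of a point. Its homotopy groups are finitely generated [Dw].
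- There are maps $H(M)\to\mathcal H$, compatible with product with an interval and with codimension-zero embeddings. Their connectivity is bounded below by an increasing linear function of the minimum of the dimension and the connectivity of $M$.

The next statement is a quantitative form of Waldhausen's tube theorem [Wa]; see also [AIS, OAI].

**Proposition 2.1.** *There is a constant $c_0$ such that $\mathcal E_{k,l}\to\mathcal F$ is $D$-connected whenever $D\ge1$ and $k,l\ge c_0D$. For every $D$, the $D$-th Postnikov sections of $\mathcal F$ and $\mathcal H$ are equivalent.*

*Proof.* Let $k,l\ge4$. Let $A_0$ be a thin tubular neighbourhood of $S^{k-1}\subset S^{N-1}$, with boundary $M=S^{k-1}\times S^{l-1}$. For $g\in\mathcal E_{k,l}$, the manifold $W=A(g)\setminus\operatorname{int}A_0$ is a simply connected $h$-cobordism on $M$, hence a collar. A single $A_0$ works for any compact family. Spaces of collar embeddings are contractible, so $g\mapsto W$ gives $\mathcal E_{k,l}\simeq H(M)$.

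The same argument applies to the larger space $\mathcal E'_{k,l}$ in which we require only that $\phi$ be standard. Thus $\mathcal E_{k,l}\simeq\mathcal E'_{k,l}$.

The connectivity of $\mathcal E'_{k,l}\to\mathcal F_{k,l}$ tends to infinity with $l-k$. Indeed, general position makes a family of markings into a family of embedded spheres, isotopic to the constant family. Isotopy extension carries the domains along. It follows that $\mathcal F\simeq\operatorname{hocolim}\mathcal E_{k,l}$.

Now
$$A(g\oplus s^2)\cong\{(u,s)\in S^{N-1}\times\mathbb R:s^2\le-g(u)\}$$
is $A(g)\times I$ with rounded corners. So positive stabilization is the standard composite
$$H(M)\to H(M\times I)\to H(S^{k-1}\times S^l).$$
Its connectivity grows at least linearly with $\min(k,l)$. The symmetry $g\mapsto-g$ identifies $\mathcal E_{k,l}$ with $\mathcal E_{l,k}$ and exchanges the two stabilizations, so the same holds for negative stabilization. Both assertions follow. ∎

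We also need the following results.

**(T1) The cyclotomic trace** [BHM, Du, R1, R2]. After completion at any prime there is a cofibre sequence
$$\Sigma^{-1}Wh\longrightarrow\mathbb{CP}^\infty_{-1}\longrightarrow\Phi,$$
where $\Phi$ is the fibre of $K(\mathbb Z)\to TC(\mathbb Z)$. The spectrum $\mathbb{CP}^\infty_{-1}$ has one cell in each even dimension $\ge-2$, and collapsing its bottom two cells gives $\Sigma^\infty\mathbb{CP}^\infty$. At the prime 2, $\Phi$ is the fibre of a map from a shift of $ku$ to a shift of $ko$ [R1, §3].

**(T2) The space $G/O$.** Localized at any prime, $G/O\simeq BSO\times\operatorname{Cok}J$ (Sullivan; see [MM, Ch. 5]). The space $\operatorname{Cok}J$ is $KU$-acyclic [HS]. At an odd prime its homotopy groups are the cokernel of the $J$-homomorphism.

The representation ring of $SO(2r+1)$ is polynomial. The Atiyah–Segal completion theorem [AS] therefore shows that the K-theory of the skeleta of $BSO(2r+1)$ is pro-isomorphic to a system of free abelian groups in even degree. Universal coefficients give $KU_1(BSO(2r+1))=0$. Passing to the colimit and using (T2), we obtain
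$$KU_1(G/O)_{(2)}=0.\tag{2.1}$$

## 3. The obstruction

Let $Q$ be closed and connected. A smooth function $F:Q\times\mathbb R^N\to\mathbb R$ *generates* $L\subset T^*Q$ if $0$ is a regular value of $\nabla_wF$ and $(x,w)\mapsto(x,d_xF)$ maps its zero set diffeomorphically onto $L$. Such an $L$ is an exact Lagrangian.

We say that $F$ has *tube* $g:Q\to\mathcal T_N$ if, for some $C$,
$$|\nabla_wF-\nabla g_x|\le C,\qquad |d_xF|\le C(1+|w|^2).\tag{3.1}$$
In that case there are $\delta>0$ and $R\ge1$ with $|\nabla_wF|\ge\delta|w|$ for $|w|\ge R$.

**Proposition 3.1.** *Suppose $L$ is generated by a function whose tube underlies a map $a:Q\to\mathcal F_{k,l}$. If $L$ is Hamiltonian isotopic to the zero section, then $a$ is homotopic in $\mathcal F$ to a map into $\mathcal G$.*

Related statements appear in [Kr, OAI]. We prove this version with two lemmas. The first adapts the Chaperon–Sikorav construction [Si].

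**Lemma 3.2.** *If $L$ is generated by a function with tube $g$, then any Hamiltonian image of $L$ is generated by a function with tube $g\oplus g'$, where $g'$ is a constant nondegenerate quadratic form.*

*Proof.* Cut off the Hamiltonian, subdivide time, and fragment using a partition of unity on $Q$. This reduces us to a $C^1$-small Hamiltonian diffeomorphism $\varphi$ with compact support in $T^*U$, where $U\cong\mathbb R^{\dim Q}$ is a chart. Such a map has the form
$$\varphi(x+\partial_\eta S,\eta)=(x,\eta+\partial_xS)$$
for a compactly supported function $S(x,\eta)$ with small second derivatives.

Choose compactly supported smooth maps $\rho(x)$, $\sigma(\xi)$ and $\chi(w)$ such that:

- $\rho=1$ near the projection of $\operatorname{supp}S$ to $U$;
- $\sigma(\xi)=\xi$ for $|\xi|\le1+\sup|\partial_\eta S|$;
- $\chi=1$ for $|w|\le R+1$, and $|w||\nabla\chi|\le\varepsilon$ everywhere.

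Set
$$F'(x;w,\xi,\eta)=F\big(x+\rho(x)\chi(w)\sigma(\xi),\,w\big)-\langle\xi,\eta\rangle+S(x,\eta),$$
and extend by $F-\langle\xi,\eta\rangle$ for $x\notin U$. The difference $F'-F+\langle\xi,\eta\rangle$ has bounded first derivatives. Hence $F'$ has tube $g\oplus(-\langle\xi,\eta\rangle)$.

By (3.1), the contribution of $\nabla\chi$ to $\nabla_wF'$ is $O(\varepsilon|w|)$. For small $\varepsilon$ there are therefore no fibre-critical points with $|w|\ge R$. The equation $\partial_\eta F'=0$ reads $\xi=\partial_\eta S$. So $\chi=1$ and $\sigma(\xi)=\xi$ near every fibre-critical point.

Where $\rho\equiv1$, the critical equations are
$$\nabla_wF(x+\xi,w)=0,\qquad\eta=\partial_xF(x+\xi,w),\qquad\xi=\partial_\eta S(x,\eta).$$
The first cuts out the old critical set transversely in the variables $(x+\xi,w)$. The second then determines $\eta$, and the third determines $x$, both transversely. The generated point is $(x,\eta+\partial_xS)=\varphi(x+\xi,\eta)$.

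Near every other $x$, the function $S$ vanishes identically. The equations become $\xi=0$, $\eta=\rho\,\partial_xF$ and $\nabla_wF=0$. They are transverse and generate $L$, which equals $\varphi(L)$ there. ∎

**Lemma 3.3.** *If a function with tube $g$ generates the zero section, then a stabilization of $g$ is homotopic to a family of quadratic forms.*

*Proof.* The critical set projects diffeomorphically to $Q$. So each $F_x$ has exactly one critical point, and it is nondegenerate. Normalize the critical value to $0$. Let $V\to Q$ be the positive eigenbundle of the Hessians. After adding negative squares, assume
$$N\ge2\operatorname{rank}V+\dim Q+2.\tag{3.2}$$

Approximate $g$ by a smooth family, and interpolate from $F$ to $g$ on a shell $R_1\le|w|\le2R_1$. By (3.1), this creates no critical points if the approximation is close and $R_1$ is large. Thus we may assume $F=g$ for $|w|\ge R_0$.

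Write $w=ru$ with $|u|=1$. Choose $\delta>0$ so that no $g_x|_{S^{N-1}}$ has a critical value in $[-\delta,\delta]$. Choose $T$ larger than $|F|$ and $|g|$ on $\{r\le R_0\}$, and then $R_2>R_0$ with $T/R_2^2<\delta$. Let $\mu(r)$ be smooth and convex, zero for $r\le R_2$ and positive for $r>R_2$. Put
$$\widehat F_x=F_x+r^2\mu(r),\qquad A_x^t=\{\widehat F_x\le t\}.$$
These sublevel sets are compact. For $r\ge R_0$ they are given by
$$g_x(u)+\lambda_t(r)\le0,\qquad \lambda_t(r)=\mu(r)-t/r^2.$$

For $t>0$ we have $\lambda_t'>0$. For $-T\le t\le0$, the function $\lambda_t$ is convex with minimum in $[0,\delta)$. By the choice of $\delta$, the only critical point of $\widehat F_x$ with value in $[-T,T]$ is the original one.

The set $A_x^T$ is a star-shaped ball with boundary transverse to the rays. A radial isotopy makes this family constant.

The set $A_x^{-T}$ is $\{g_x(u)+\lambda_{-T}(r)\le0\}$. Deform $\lambda_{-T}$ to $\frac14(r-r^{-1})^2$ through proper functions on $(0,\infty)$ with a single critical point, a minimum with value in $[0,\delta)$. The zero level remains regular. Under stereographic projection $\mathbb R^N\subset S^N$, this gives an isotopy of families from $A_x^{-T}$ to $A(g_x\oplus s^2)$.

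By parametrized Morse theory, $A_x^{-T}$ is also isotopic to the ball $A_x^T$ with a thin tubular neighbourhood of the ascending disc removed and corners rounded. The ascending discs form a family of neat embeddings
$$(D(V_x),S(V_x))\to(D^N,S^{N-1}).$$
By (3.2), any two such families are homotopic, and then isotopic by general position. So the homotopy class of $g\oplus s^2$ depends only on $V$ and $N$.

Apply the same argument to the family of Hessian quadratic forms in place of $F$. It has the same $V$ and $N$, which proves the lemma. ∎

*Proof of Proposition 3.1.* The two lemmas give a homotopy from a stabilization of the tube to a quadratic family. Lift this homotopy through the fibration that forgets the marking. ∎

## 4. The construction

A *fibred chart* consists of open sets $E\subset\mathbb R^n$ and $B\subset\mathbb R^{n'}$, with $n'\ge1$, and a proper submersion
$$(b,v):E\longrightarrow B\times S^{N-1}.$$
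We require $B$ to be diffeomorphic to the interior of a compact manifold. Based maps and homotopies on its one-point compactification $B^+$ can then be taken constant near infinity. The *collapse map* of the chart is
$$\gamma_E:S^n\longrightarrow E^+\xrightarrow{\ b\ }B^+.$$

**Proposition 4.1.** *Fix a fibred chart and a based map $y:B^+\to\mathcal F_{k,l}$, where $k+l=N$. Suppose $\Gamma y:B^+\to SG(N)$ is null-homotopic. Then there is a local Lagrangian knot $L_y\subset T^*\mathbb R^n$ whose Hamiltonian isotopy class depends only on the chart and the homotopy class of $y$.*

*For a closed connected $Q$ and a map $f:Q\to S^n$, there is also an exact Lagrangian $L_{y,f}\subset T^*Q$ diffeomorphic to $Q$. If $y\gamma_Ef$ is not homotopic in $\mathcal F$ to a map into $\mathcal G$, then $L_{y,f}$ is not Hamiltonian isotopic to the zero section. If this hypothesis holds for $f=\mathrm{id}_{S^n}$, then $L_y$ is nontrivial.*

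*Proof.* Let $g_b$ be a smooth family underlying $y$, equal to $g_0$ outside a compact set $B_0$. Choose a compactly supported function $\rho$ on $B$ that equals $1$ on an open set $B_1\supset B_0$. Let $b_1$ be the first coordinate on $B$. For a large constant $\kappa$, define
$$F(x,w)=g_{b(x)}(w)-\rho(b(x))\,e^{\kappa b_1(x)}\langle v(x),w\rangle$$
on $E\times\mathbb R^N$, and put $F=g_0$ elsewhere.

To make $F$ smooth, cut off $g_b-g_0$ in a ball $|w|\le\varepsilon$. The gradient of the modified $g_b$ is $O(\varepsilon)$ on this ball. Over $B_1$, the gradient of the linear term is bounded below. So for $\varepsilon$ small, chosen after $\kappa$, the modification does not affect the critical set.

Where $b\notin B_0$, the function $F_x$ is $g_0$ plus a linear function. It generates a graph, which is the zero section outside the compact set $b^{-1}(\operatorname{supp}\rho)$. It remains to work over $B_1$.

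*Transversality.* Write $w=e^{\kappa b_1}u$. The critical equation is
$$\nabla g_{b(x)}(u)=v(x).\tag{4.1}$$
Varying $u$ radially changes the left side in the direction $v$. Varying $x$ with $b$ fixed changes the right side in every direction perpendicular to $v$. So (4.1) is transverse, and its solutions form an immersed Lagrangian.

*Injectivity.* This is the momentum separation argument of [OAI]. The generated covector is
$$e^{2\kappa b_1}\Big(\partial_bg_b(u)\circ db-\kappa\langle v,u\rangle\,db_1-\langle dv,u\rangle\Big).$$
Suppose two solutions $u,u'$ over the same $x$ give the same covector. Since $(b,v)$ is a submersion, the $dv$ and $db$ components agree separately. The $dv$ component gives $u-u'=cv$ for some real $c$. The $db_1$ component then gives
$$\partial_{b_1}g_b(u)-\partial_{b_1}g_b(u')=\kappa c.$$
Solutions of (4.1) lie in a ball independent of $\kappa$. On that ball the functions $\partial_{b_1}g_b$ have a common Lipschitz constant $C$. Hence $\kappa|c|\le C|c|$, and $u=u'$ if $\kappa>C$. We obtain an embedded Lagrangian $L_y$.

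*Diffeomorphism type.* A solution of (4.1) is determined by $x$ and the direction of $u$. Thus, over $B_1$, the critical set is the pullback of the fibre bundle $E\to B\times S^{N-1}$ along
$$(b,z)\mapsto(b,\Gamma(g_b)z).$$
This map is homotopic to the identity by a compactly supported homotopy. The pullback is therefore isomorphic to $E$ by an isomorphism that is the identity outside a compact set. So $L_y$ is diffeomorphic to $\mathbb R^n$ relative to infinity, and it is a local knot.

The constants can be chosen uniformly along a homotopy of $y$ and of the auxiliary choices. This gives a compactly supported Lagrangian isotopy, hence a Hamiltonian one.

*Closed bases.* Extend $F$ by $g_0$ to $S^n=\mathbb R^n\cup\{\infty\}$. By magnifying a neighbourhood of a regular value, homotope $f$ so that it is a submersion over a ball containing $b^{-1}(\operatorname{supp}\rho)$. Let $L_{y,f}$ be generated by $F(f(x),w)$. Over that ball it is the product of the knotted disc with a fibre of $f$, and elsewhere it is the zero section. So it is embedded and diffeomorphic to $Q$. Its tube underlies $y\gamma_Ef$, and Proposition 3.1 applies.

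Finally, a compactly supported isotopy of $T^*\mathbb R^n$ extends to $T^*S^n$, which gives the last assertion. ∎

## 5. Odd dimensions

Let $P^d=S^{d-1}\cup_2e^d$. For even $d$, both $KU_1(P^d)$ and $\widetilde{KU}{}^0(P^d)$ are $\mathbb Z/2$. For a based map $y:P^d\to X$, let
$$h(y)\in KU_1(X)$$
be the image of the generator. Here $X$ is regarded as a space, even if it is an infinite loop space. The function $h$ is additive in $y$, and its values have order at most two.

For large $d$, Adams [Ad] constructed a $KU$-equivalence $P^{d+8}\to P^d$. Precomposition with it preserves $h$.

### Families of tubes detected by K-homology

**Proposition 5.1.** *Given $r\ge2$ and an even residue class modulo 8, there are an arbitrarily large $d_0$ in that class and maps $y_1,\dots,y_r:P^{d_0}\to\mathcal F$ such that every $\Gamma y_i$ is null-homotopic and the $h(y_i)$ are distinct.*

*Proof.* For a spectrum $X$, put $\Pi_d(X)=\operatorname{colim}_j[P^{d+8j},X]$, using the Adams map. This functor takes cofibre sequences to long exact sequences and is unchanged by 2-completion. The theorems of Mahowald and Bousfield ([Ma] and [Bo, §4]) give a 2-local long exact sequence
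$$\cdots\to\Pi_d(X)\to[P^d,KO\wedge X]\xrightarrow{\psi^3-1}[P^d,KO\wedge X]\to\cdots.\tag{5.1}$$
In particular, each $\Pi_d(\mathbb S)$ is finite. So are $\Pi_d(ko)$ and $\Pi_d(ku)$, by Bott periodicity. By (T1), the image of
$$\Pi_d(\Sigma^{-1}Wh)\longrightarrow\Pi_d(\Sigma^\infty\mathbb{CP}^\infty)\tag{5.2}$$
has finite index.

*Step 1: many periodic classes.* Let $d$ be even, and let $\mathcal L$ be the universal complex line bundle. For a stable map $z:P^d\to\mathbb{CP}^\infty$, define
$$f_z(t)=z^*(\mathcal L^t-1)\in\mathbb Z/2,\qquad t\in\mathbb Z.$$
This depends only on the class of $z$ in $\Pi_d$.

Pairing with $\mathcal L^t-1$ identifies
$$[P^d,KU\wedge\mathbb{CP}^\infty]=\widetilde{KU}_d(\mathbb{CP}^\infty)/2$$
with the locally constant functions $\mathbb Z_2\to\mathbb Z/2$ that vanish at $0$. Indeed, the basis dual to the powers of $\mathcal L-1$ becomes the Mahler basis $\binom tj$, $j\ge1$. For $u=3$ or $u=-1$, the operation $\psi^u$ acts by $f(t)\mapsto f(t/u)$.

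The characteristic function of
$$2^i\{u\in\mathbb Z_2^\times:u\equiv1\text{ or }3\bmod8\}$$
is fixed by $\psi^3$. Its realification therefore lifts to $\Pi_d$ by (5.1). Realification followed by complexification is $1+\psi^{-1}$. So this lift $z$ has $f_z$ equal to the characteristic function of $2^i\mathbb Z_2^\times$.

Letting $i\ge1$ vary, we see that the homomorphism $z\mapsto f_z|_{2\mathbb Z}$ has infinite image. It still has infinite image on the finite-index subgroup given by (5.2).

*Step 2: detection by $h$.* Let $y:P^d\to\mathcal H$, and let $z:P^d\to\mathbb{CP}^\infty$ be the stable map obtained from it by (T1). We claim that
$$h(y)=0\quad\Longrightarrow\quad f_z|_{2\mathbb Z}=0.\tag{5.3}$$

Suppose $h(y)=0$. Then $y$ factors through a map of spaces $\iota:P^d\to Z$, where $Z$ is a finite complex and $\iota_*=0$ on $KU_1$. The trace gives a 2-adic stable map $Z\to\mathbb{CP}^\infty$ extending $z$. Approximate it modulo 4 by an integral stable map $\tilde z$. Stable maps out of $P^d$ are killed by 4, so $\tilde z\iota=z$.

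Using the unstable Adams operation on $Z$, form
$$\omega=\psi^2\tilde z^*(\mathcal L^t-1)-\tilde z^*(\mathcal L^{2t}-1)\in\widetilde{KU}{}^0(Z).$$
The Chern character commutes with stable maps, and $\psi^2$ multiplies its component in degree $2j$ by $2^j$. Hence $\operatorname{ch}\omega=0$, so $\omega$ is torsion. The torsion subgroup of $KU^0(Z)$ is naturally $\operatorname{Ext}(KU_1(Z),\mathbb Z)$, so $\iota^*\omega=0$.

On the other hand, $\psi^2$ acts on $\widetilde{KU}{}^0(P^d)$ by $2^{d/2}=0$, because the generator is pulled back from $S^d$. Thus $\iota^*\omega=f_z(2t)$. This proves (5.3).

*Step 3: conclusion.* By Steps 1 and 2, the order of $h([P^d,\mathcal H])$ tends to infinity along the given residue class.

The same holds for $\mathcal F$. The group $[P^d,\mathcal F]$ is finite, and each equation $h(y)=0$ is witnessed by a factorization through a finite complex. Apply Proposition 2.1 with $D$ larger than $d$ and than the dimensions of these finitely many complexes. The resulting isomorphism $[P^d,\mathcal F]\cong[P^d,\mathcal H]$ maps $\ker h$ into $\ker h$.

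Finally, $\Gamma$ induces a homomorphism from $[P^d,\mathcal F]$ to the finite group $\Pi_d(\mathbb S)$, which depends only on $d$ modulo 8. For large $d$, its kernel contains $r$ elements with distinct values of $h$. Precompose them with a sufficiently high iterate of the Adams map. ∎

### A fibred chart detected by K-homology

We use a theorem of Crowley, Schick and Steimle [CSS, Theorem 1.1]. For every $j\ge1$, the group $\pi_{8j-6}\operatorname{Diff}_\partial(D^6)$ contains an element of order two whose associated homotopy sphere $\Sigma^{8j+1}$ has nonzero $\alpha$-invariant in $KO_{8j+1}=\mathbb Z/2$.

**Proposition 5.2.** *Let $j\ge1$, let $d\ge8j+6$ be even, and put $N=8j-5$ and $n=d+8j+1$. There are a fibred chart and a based map $e:B^+\to P^d$ such that $e\gamma_E:S^n\to P^d$ is nonzero on $KU_1$. The chart can be chosen invariant under simultaneous translation of the last coordinates of $E$ and $B$.*

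*Proof.* Put $m=N-1=8j-6$. The class of [CSS] has order two, so it extends to a map $P^{m+2}\to B\operatorname{Diff}_\partial(D^6)$. Extending diffeomorphisms by the identity gives a smooth $S^6$-bundle over $P^{m+2}$.

*Its vertical tangent bundle is stably trivial.* By the Alexander trick, the bundle is fibrewise homeomorphic to $P^{m+2}\times S^6$. The vertical tangent bundle is stably trivial on $P^{m+2}\vee S^6$. It is therefore stably pulled back from a map
$$\xi:P^{m+2}\wedge S^6=P^{8j+2}\to BO.$$
Its spherical fibration is invariant under fibrewise homeomorphism, hence is stably trivial. The map $[P^{m+2}\wedge S^6,BG]\to[P^{m+2}\times S^6,BG]$ is injective, so $J\xi=0$.

By [Ad, Theorems 1.1 and 1.3], $\pi_iBO\to\pi_iBG$ is split injective for $i=8j+1$ and $i=8j+2$. The natural exact sequence
$$0\to\pi_{8j+2}(X)/2\to[P^{8j+2},X]\to\pi_{8j+1}(X)[2]\to0$$
then shows that $\xi=0$.

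*The chart.* Pull the sphere bundle back along
$$\mathbb{RP}^2\times S^m\to\mathbb{RP}^2\wedge S^m=P^{m+2}.$$
The total space $E_0$ is a closed manifold of dimension $8j+2$. Its stable tangent bundle is the pullback of that of $\mathbb{RP}^2$.

Embed $\mathbb{RP}^2\subset\mathbb R^d$ and $E_0\subset\mathbb R^{n-1}$. Both normal bundles have rank $d-2>\dim E_0$, so the second is isomorphic to the pullback of the first. Tubular neighbourhoods $B'$ and $E'$ thus come with a proper submersion $E'\to B'\times S^m$. Set $B=B'\times\mathbb R$ and $E=E'\times\mathbb R$.

The Thom space $B^+$ has cells in dimensions $d-1$, $d$ and $d+1$, and its $d$-skeleton is $P^d$. Together with the collapse $S^{d+1}\to B^+$, this gives a homology equivalence, hence a homotopy equivalence, $P^d\vee S^{d+1}\to B^+$. Let $e$ be the projection to $P^d$.

*The K-homology class.* Both $E$ and $B$ are spin, as open subsets of Euclidean space. The class $(\gamma_E)_*[S^n]\in\widetilde{KO}_n(B^+)$ is Poincaré dual to
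$$b_!(1)\in KO^{-8j}(B)\cong KO^0(\mathbb{RP}^2)=\mathbb Z\oplus\mathbb Z/4.$$
Its rank is $\hat A(S^m\times S^6)=0$.

Restrict $b_!(1)$ to $\mathbb{RP}^1$ and push forward to a point. The result is the $\alpha$-invariant of
$$b^{-1}(\mathbb{RP}^1)\cong(S^1\times S^m\times S^6)\#\Sigma$$
for some spin structure. The first summand bounds for each of its spin structures, so this invariant is $\alpha(\Sigma)\ne0$.

Thus $b_!(1)$ has rank zero and is nonzero on $\mathbb{RP}^1$. It generates the summand $\mathbb Z/4$, so its complexification is the nonzero torsion element of $KU^0(\mathbb{RP}^2)$. Consequently $(\gamma_E)_*[S^n]$ is the nonzero torsion element of $\widetilde{KU}_n(B^+)=KU_1(P^d)\oplus\mathbb Z$. It survives under $e$. ∎

### Proof of Theorem B

Fix $r\ge2$ and an even residue class modulo 8. Take $y_1,\dots,y_r$ from Proposition 5.1. These maps and the null-homotopies of $\Gamma y_i$ exist at a finite stage $\mathcal F_{k,l}$. We may assume $k+l=8j-5$. This stage is now fixed.

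For each sufficiently large $d\equiv d_0\pmod8$, take the chart of Proposition 5.2 and form
$$y_i':B^+\xrightarrow{\ e\ }P^d\longrightarrow P^{d_0}\xrightarrow{\ y_i\ }\mathcal F_{k,l},$$
where the middle map is an iterate of the Adams map. The class $a_i=y_i'\gamma_E\in\pi_n\mathcal F$ sends $[S^n]$ to $h(y_i)\in KU_1(\mathcal F)$. As $d$ and its residue class vary, $n=d+8j+1$ takes all sufficiently large odd values.

Choose $i$ with $h(y_i)\ne0$, and let $Y\to Q\xrightarrow{f}S^n$ be as in Theorem B. The K-homology fundamental class of $Y$ maps to an odd multiple of $[S^n]$. So the image of
$$(a_if)_*:KU_1(Q)\to KU_1(\mathcal F)$$
contains $h(y_i)$, an element of order two. By (2.1), $a_if$ cannot factor up to homotopy through $\mathcal G$. Proposition 4.1 gives the required Lagrangian.

For the first class of examples, take $Y=Q$ and $f$ of degree one. For the second, we may assume $\dim Q=n+1$. Choose a connected two-sided hypersurface $Y$ and an embedded loop that meets it once, transversely. Then $Y$ is spin$^c$, and the Pontryagin–Thom map $Q\to S^n$ of the framed loop has degree $\pm1$ on $Y$. The hypothesis is clearly preserved by taking products. ∎

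### The number of knots

Write $*$ for juxtaposition in the last coordinate, both of local knots and of compactly supported maps on $B$. It is well defined on Hamiltonian isotopy classes. Let $\bar y$ be the reflection of $y$ in that coordinate.

Translation invariance of the chart gives $L_{y*y'}\simeq L_y*L_{y'}$. The map $y*\bar y$ is null-homotopic, so $L_{y*\bar y}$ is isotopic to a graph and is trivial.

Suppose $L_{y_i'}\simeq L_{y_{i'}'}$ with $i\ne i'$. Then the knot associated with $y_i'*\bar y_{i'}'$ is trivial. But its class in $\pi_n\mathcal F$ is $a_i-a_{i'}$, whose K-homology image $h(y_i)-h(y_{i'})$ has order two. This contradicts (2.1) and Proposition 4.1. So there are at least $r$ distinct local knots in every sufficiently large odd dimension.

## 6. Even dimensions

In this section $n$ is large and even, $p$ is a large prime depending on $n$, and $q=2p-2$. In the $p$-local stable stems, put
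$$\theta_{c,t}=\beta_1^{c-1}\beta_t\qquad(c,t\ge1).$$
Writing $s=c+t-1$, its degree is
$$|\theta_{c,t}|=\big(cp+(t-1)(p+1)\big)q-2c=2(sp^2-cp-s).\tag{6.1}$$

We use four classical results.

**(E1)** (Toda [To].) In positive degrees up to $p^3$, the $p$-primary stable stems are the direct sum of the image of $J$ and groups $\mathbb Z/p$ generated by the classes $\theta_{c,t}$ and $\alpha_1\theta_{c,t}$. The image of $J$ lies in degrees $\equiv-1\pmod q$, and $|\alpha_1|=q-1$. Note that $c\le s<0.6p$ in this range.

**(E2)** Every $\beta_t$ desuspends to $S^d$ when $d\ge3p^2$. Indeed, $\beta_t$ is obtained by iterating Smith's self-map [Sm], of degree $2p^2-2$, of a complex whose cells span $2p$ dimensions. By the Freudenthal theorem, that self-map exists as a map of spaces once the bottom cell has dimension at least $2p^2+2p$.

**(E3)** (Mitchell [Mi].) The class $\beta_1$ maps to zero in $K_*(\mathbb Z)$.

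**(E4)** (Burghelea–Lashof [BL], with Igusa's stable range [Ig].) There is a constant $c_1$ such that the Gromoll homomorphism
$$\pi_mB\operatorname{Diff}_\partial(D^e)\to\Theta_{m+e}$$
is surjective after inverting 2 whenever $m\ge2$ and $e\ge c_1m$.

One can also read (E4) from Hatcher's spectral sequence [Hat]. Put $X_e=\widetilde{\operatorname{Diff}}_\partial(D^e)/\operatorname{Diff}_\partial(D^e)$. The obstruction to lifting a homotopy sphere lies in the image of $\pi_mX_{e-1}\to\pi_{m-1}X_e$. In the stable range and away from 2, the spectral sequence shows that the source is generated by families of concordances of $D^{e-1}$. These map to zero in the target.

### Choosing the prime

**Lemma 6.1.** *For every sufficiently large even $n$ there are a prime $p$, with $0.6p^3\le n\le0.8p^3$, and integers $c,t,i$ such that*
$$n=|\theta_{c,t}|+2i,\qquad 0.1p\le c\le0.25p,\qquad 1\le t\le i\le p-3.$$
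*Moreover, $\pi_n^s$ has no $p$-torsion.*

*Proof.* Put $\nu=n/2$, $X=(\nu/0.4)^{1/3}$ and $I=[X,(\nu/0.3)^{1/3}]\subset[X,2X]$. Matomäki, Radziwiłł, Shao, Tao and Teräväinen [MRSTT, §1, "Equidistribution estimate"] prove that, for any fixed smooth $\mathbb Z^2$-periodic function $W$,
$$\sum_{p\in I}W\Big(\frac\nu p,\frac\nu{p^2}\Big)=\int_IW\Big(\frac\nu x,\frac\nu{x^2}\Big)\frac{dx}{\log x}+O\Big(\frac X{\log^2X}\Big).$$
Their hypothesis $\nu=O(\exp(\log^{3/2-\varepsilon}X))$ holds because $\nu=O(X^3)$.

Take $W(u_1,u_2)=W_1(u_1)W_2(u_2)$, where $W_1$ and $W_2$ are nonnegative, nonzero, and supported modulo 1 in $(0.1,0.4)$ and $(0.8,0.9)$ respectively.

On $I$, the derivative of $\nu/x^2$ has absolute value between $0.6$ and $0.8$. So $W_2(\nu/x^2)$ is bounded below on $\gg X$ disjoint intervals of fixed length. The derivative of $\nu/x$ has size $\asymp X$, so $W_1(\nu/x)$ is bounded below on a fixed proportion of each of these intervals. The integral is thus $\gg X/\log X$. Hence there is a prime with
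$$0.3\le\nu/p^3\le0.4,\qquad\{\nu/p\}\in(0.1,0.4),\qquad\{\nu/p^2\}\in(0.8,0.9).$$

Write $\nu=\nu_2p^2+\nu_1p+\nu_0$ in base $p$, and put
$$s=\nu_2+1,\qquad c=p-\nu_1,\qquad i=s+\nu_0,\qquad t=s-c+1.$$
Then $\nu=sp^2-cp-s+i$. Also $0.3p<s\le0.4p+1$, $0.1p\le c\le0.2p+1$ and $s\le i\le0.8p+1$. These give the stated formula and inequalities.

If $\pi_n^s$ had $p$-torsion, (E1) would give $\nu=s'p^2-c'p-s'$ with $1\le c'\le s'<0.6p$. Then $s'=\lceil\nu/p^2\rceil=s$. Reducing modulo $p$ gives $p\mid i$, a contradiction. ∎

### A nonzero product

For $1\le i\le p-3$, the $2i$-skeleton of $\mathbb{CP}^\infty_{-1}$ is $p$-locally a wedge of spheres, because its cell dimensions differ by less than $q$. Let $x_i\in\pi_{2i}(\mathbb{CP}^\infty_{-1})_{(p)}$ be the inclusion of the top summand. We use the same name for its image in $\pi_{2i}^s(\mathbb{CP}^\infty)_{(p)}$.

**Lemma 6.2.** *If $c\ge2$, $1\le t\le i\le p-3$ and $|\theta_{c,t}|+2i<p^3$, then $\theta_{c,t}x_i\ne0$ in $\pi_*^s(\mathbb{CP}^\infty)_{(p)}$.*

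*Proof.* Use the Atiyah–Hirzebruch spectral sequence, and write $\zeta[e]$ for a stable class $\zeta$ on the $2e$-cell. The product is represented by the permanent cycle $\theta_{c,t}[i]$. We show that it is not hit.

At $p$, the spectrum $\Sigma^\infty\mathbb{CP}^\infty$ splits according to the residue of $e$ modulo $p-1$. So the source of a differential would be a class $\zeta[e]$ with
$$e=i+j(p-1),\qquad j\ge1,\qquad |\zeta|=|\theta_{c,t}|+1-jq.$$
Thus $|\zeta|\equiv1-2c\pmod q$. Since $2\le c<0.6p$, (E1) forces $\zeta$ to be a unit multiple of some $\alpha_1\theta_{c-1,t'}$. Comparing degrees with (6.1) gives
$$j=p-1+(t-t')(p+1).$$
Hence $1\le t'\le t$, and
$$e\equiv i+1-(t-t')\pmod p.$$
The right side lies between $2$ and $p-2$, so $p\nmid e$.

For the generator $z\in H^2(\mathbb{CP}^\infty;\mathbb F_p)$, we therefore have $\mathcal P^1z^e=e\,z^{e+p-1}\ne0$. The first possible differential is $d_q$, which is dual to $\mathcal P^1$ followed by multiplication by $\alpha_1$. It sends $\theta_{c-1,t'}[e+p-1]$ to a unit multiple of $\zeta[e]$. So $\zeta[e]$ is a $d_q$-boundary and supports no nonzero differential. ∎

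### The knot

Choose $p,c,t,i$ by Lemma 6.1. Use Proposition 2.1 to identify the Postnikov sections of $\mathcal F$ and $\mathcal H$ through degree $2n$.

*A tube family in degree $O(p^2)$.* The spectrum $\Phi$ in (T1) is a $K(\mathbb Z)$-module, so $\beta_1$ annihilates its homotopy by (E3). Thus $\beta_1x_i$ lifts to the $p$-completion of $\Sigma^{-1}Wh$. Multiply a lift by $\beta_1$. The result is killed by $p$, so it comes from an integral class. We obtain
$$y_0\in\pi_{d_0}\mathcal F,\qquad py_0=0,\qquad d_0=2|\beta_1|+2i,$$
whose trace is $\beta_1^2x_i$. Here $3p^2\le d_0\le4p^2$.

By Proposition 2.1, $y_0$ is represented in some $\mathcal F_{k,l}$ with
$$d_0+2<N=k+l\le c_2p^2,$$
where $c_2$ is an absolute constant. Since
$$|\beta_1^2|<d_0<|\beta_1^2|+2p=|\beta_2|,$$
(E1) shows that $\pi_{d_0}SG(N)=\pi_{d_0}^s$ has no $p$-torsion. So $\Gamma y_0$ is null-homotopic in $SG(N)$.

*The chart.* Choose an absolute constant $C$ so large that $\ell=C|\beta_1|$ satisfies $\ell\ge(c_1+1)N$. For large $p$ we have $c\ge C+3$ and $n\ge2\ell+2$.

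The class $\beta_1^C$ has odd order, so it is represented by a framed homotopy sphere $\Sigma^\ell$ [KM]. Put $m=N-1$. By (E4), $2^r\Sigma$ comes from $\pi_mB\operatorname{Diff}_\partial(D^{\ell-m})$ for all large $r$. Choose such an $r$ with $2^r\equiv1\pmod p$. Then
$$Z=(S^m\times S^{\ell-m})\#\,2^r\Sigma$$
fibres smoothly over $S^m$ and has a stable framing that represents $\beta_1^C$.

Embed $Z$ in $\mathbb R^n$ with this normal framing. Its tubular neighbourhood
$$E=\mathbb R^{n-\ell}\times Z\longrightarrow\mathbb R^{n-\ell}\times S^m$$
is a fibred chart. Its collapse map $\gamma_E:S^n\to S^{n-\ell}$ represents $\beta_1^C$.

By (E2), there is a map $\gamma':S^{n-\ell}\to S^{d_0}$ that represents $\beta_1^{c-C-3}\beta_t$. Apply Proposition 4.1 to $y=y_0\gamma'$. The class $a=y\gamma_E\in\pi_n\mathcal F$ has trace $\theta_{c,t}x_i$. Lemma 6.2, applied with $c+1$ in place of $c$, gives
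$$a\circ\beta_1\ne0\quad\text{in }\pi_*(\mathcal F)_{(p)}.$$

*Nontriviality.* Suppose $a$ were the image of a class $z\in\pi_n(G/O)$. By Lemma 6.1 and (T2), $z$ lies $p$-locally in the factor $BSO$. The groups $\pi_*(BSO)_{(p)}$ are torsion-free, so $z\circ\beta_1=0$ at $p$. This is a contradiction.

Thus $a$ does not factor through $\mathcal G$. Neither does $af$, if $Q$ is a homotopy sphere and $f:Q\to S^n$ has degree one. Proposition 4.1 gives a nontrivial local knot and the required Lagrangian in $T^*Q$.

## 7. End of the proofs

*Proof of Theorem A.* Sections 5 and 6 give a nontrivial local knot and part (2) for all large $n$, together with the count in odd dimensions.

It remains to prove the second sentence of (1). Suppose $L=\varphi(\mathbb R^n)$ for a compactly supported symplectomorphism $\varphi$. Let $\tau_t$ be translation by $t$ times a fixed nonzero covector. Then $\tau_t\varphi\tau_t^{-1}(\mathbb R^n)$, for $0\le t\le T$, is a compactly supported Lagrangian isotopy starting at $L$. For large $T$ the translated support misses $\mathbb R^n$, so the isotopy ends at the flat plane. Thus $L$ is trivial. ∎

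*Proof of Corollary C.* Let $U\subset\mathbb R^n$ cover $M$. By a dilation and an affine symplectic map, place a nontrivial local knot on a fibre of $T^*U$, with its knotted part in a ball that embeds in $T^*M$. Haefliger's smooth unknotting isotopy can be shrunk into the same ball.

A Hamiltonian isotopy to the fibre in $T^*M$ would lift to a compactly supported Lagrangian isotopy of planes in $T^*U\subset\mathbb R^{2n}$. This would trivialize the knot. ∎
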